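# Lyapunov exponents of fiber-bunched cocycles beyond dimension two: a counterexample and a continuity theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Backes, Brown and Butler proved that the Lyapunov exponents of fiber-bunched $\mathrm{GL}_2(\mathbb R)$-cocycles over a subshift of finite type vary continuously. We show that this statement is false in every dimension $d\ge4$. We also prove that all exponents are continuous, in every dimension, for fiber-bunched cocycles over one-sided shifts, and over two-sided shifts under a stronger bunching condition. In particular, they are continuous for finite-state Markov products of invertible matrices of any size.

## 1. Introduction

Let $f:\Sigma\to\Sigma$ be a transitive subshift of finite type, one-sided or two-sided, with metric $d(x,y)=\theta^{\min\{|n|:x_n\ne y_n\}}$. Since $\theta\in(0,1)$ is arbitrary, we regard Hölder maps as Lipschitz. For a Lipschitz map $A:\Sigma\to \mathrm{GL}_d(\mathbb R)$ put $A^n(x)=A(f^{n-1}x)\cdots A(x)$. Its Lyapunov exponents for an ergodic measure $\mu$ are $\lambda_1(A,\mu)\ge\dots\ge\lambda_d(A,\mu)$.

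Call $A$ *$s$-bunched* if, for some $n\geq1$,
$$\sup_x\big(\|A^n(x)\|\,\|A^n(x)^{-1}\|\big)^s\theta^n<1 .$$
This condition is open in the Lipschitz topology. The case $s=1$ is *fiber bunching*.

### Previous results

There are two main continuity theorems that assume no irreducibility.

* In dimension two, Backes, Brown and Butler [BBB] proved continuity for fiber-bunched cocycles, and more generally under uniform convergence of cocycles and their holonomies. This settled Conjectures 10.12 and 10.13 of Viana [V], after the Bernoulli and Markov cases [BV, MV].
* In every dimension, Avila, Eskin and Viana [AEV] proved continuity for compactly supported i.i.d. products.

Recent quantitative refinements concern i.i.d. products [Ba] or dimension two [T]. For fiber-bunched cocycles in higher dimension, continuity is known under pinching and twisting hypotheses [DKP]. Without fiber bunching it can fail [BV, Bu].

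The natural remaining question is whether [BBB] extends to higher dimension; compare "Further perspectives" in [AEV]. To my knowledge it was open even for finite-state Markov products.

### New results

**Theorem A.** Let $d\ge4$ and $\theta\in(0,1)$. On the two-sided full shift on two symbols there are a fully supported Bernoulli measure $\mu$, a fiber-bunched $\mathrm{GL}_d(\mathbb R)$-cocycle $A$ depending only on $x_0$, and cocycles $A_N\to A$ in the Lipschitz norm, such that
$$\limsup_{N\to\infty}\lambda_1(A_N,\mu)<\lambda_1(A,\mu).$$

Write $\mu_\varphi$ for the equilibrium state of a potential $\varphi$ in a fixed Hölder space.

**Theorem B.** In every dimension, all the functions $(A,\varphi)\mapsto\lambda_i(A,\mu_\varphi)$ are continuous, for the Lipschitz topology on $A$, in each of these cases:

1. $\Sigma$ is one-sided and $A$ is fiber-bunched;
2. $\Sigma$ is two-sided and $A$ is $3$-bunched.

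**Corollary C.** Let $P$ range over irreducible stochastic matrices with a fixed set of positive entries. Attach a matrix $A_{ab}\in \mathrm{GL}_d(\mathbb R)$ to each allowed transition. All Lyapunov exponents of the resulting Markov product depend continuously on $P$ and $(A_{ab})$.

The corollary follows by taking $\theta$ small and $\varphi=\log P_{x_0x_1}$. The proofs do not use the theorems of [AEV] or [BBB]. In the two-sided case, I leave open dimension three and the optimal bunching exponent between $1$ and $3$.

### Method

Theorem B starts from an idea of Barrientos and Nisoli [BN]: replace operator norms by the conditional expected growth of individual directions in exterior powers. This makes sense for dependent noise. Its minimum over directions is superadditive, so the minimal growth rate is lower semicontinuous [BN, Appendix D].

The minimal rate can be smaller than the top exponent, because of a slow invariant subbundle, the *equator* [FK, AEV]. We therefore discount each direction by its distance from the equator, and propagate the resulting growth bound by induction on time. Excursions near the equator are controlled by a second-moment argument. The idea of inducting on the dimension of subspaces near the equator comes from [AEV].

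For Theorem A we perturb along rare words, as in [BV, Bu]. As in Sinai's lemma on two-sided potentials, each correction is placed in the middle of the block of coordinates on which it depends.

## 2. Proof of Theorem A

The notation of this section is local to it. Constants $C$ are independent of $N$.

### The cocycle

Put
$$L=1/\theta,\quad \delta=10^{-4},\quad a=1-\delta,\quad b=0.96,\quad c=0.1 .$$
Let $\Sigma=\{-1,1\}^{\mathbb Z}$, where the symbol $1$ has probability $p=10^{-5}$. Let $E_{ij}$ be the matrix unit sending $e_j$ to $e_i$, and set
$$A(x)=\operatorname{diag}(L^{ax_0},1,L^{bx_0},L^{cx_0})+E_{12}+E_{23}.$$
This cocycle is triangular and $\lambda_1(A,\mu)=0$. For $d>4$, append copies of the last diagonal entry. They have negative exponent, so it suffices to treat $d=4$.

By rescaling the coordinate axes, choose a Euclidean norm in which $E_{12}$ and $E_{23}$ are very small. Since $a<1$, this shows that $A$ is fiber-bunched. We may also assume that every cocycle uniformly near $A$ has norm at most $L^\delta$ when $x_0=-1$, and at most $L$ when $x_0=1$.

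### Markers

Call $x$ *marked* if $x_i=1$ for $|i|\le N$. This has probability $\pi=p^{2N+1}$. Call a marked point *regular* if, for both signs,
$$\sum_{i=1}^m x_{\pm(N+i)}\le-(1-\delta)m\qquad\text{for all }m\ge1.$$
Since $\int x_0\,d\mu<-(1-\delta)$, regular points have measure $c_0\pi$, with $c_0>0$ independent of $N$.

Put $M=2\lfloor c_0/(24\pi)\rfloor$, which grows exponentially in $N$. A regular point is *good* if $f^nx$ is unmarked for $0<|n|\le2M$. Regularity forces $x_{\pm(N+1)}=-1$, so any other marked block is disjoint from the central one. Hence $\mu(\text{good})\ge c_0\pi-4M\pi^2$, and
$$\liminf_{N\to\infty} M\mu(\text{good})>0. \tag{1}$$

### The perturbation

For $n\ge1$ define
$$u_n=L^{a(x_{-1}+\dots+x_{-(n-1)})},\qquad q_n=L^{b(x_1+\dots+x_{n-1})}.$$
Let $U_n=\sum_{i\le n}u_i$ and $Q_n=\sum_{i\le n}q_i$, and put $U=U_{1000N}$ and $Q=Q_{14N}$. At regular points,
$$u_n\le CL^{a(2N-(1-\delta)n)},\quad q_n\le CL^{b(2N-(1-\delta)n)},\quad U_N\ge L^{a(N-1)},\quad Q_N\ge L^{b(N-1)}. \tag{2}$$

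Define nonnegative quantities
$$s_n=L^{-2N+c(x_2+\dots+x_{n-1})}\ \ (n\ge2),\qquad h_n=\frac{U_{\max(2n,1000N)}-U_n}{U}\ \ (n\ge0),$$
$$g_0=1+L^{bx_0}Q,\qquad g_n=L^{bx_{-n}}g_{n-1}+h_{n-1}.$$
The coefficients of the perturbation are
$$z=-\frac1{UQ},\qquad \alpha_n=\frac{u_{2n-1}+u_{2n}}{Ug_{n-1}},\qquad \beta_n=-\frac{q_{2n-1}+q_{2n}}{s_n}.$$
Write $z=\sum_{n=N}^{1000N}z_n$, where the partial sum up to $n$ is $-1/(U_nQ_{\min(n,14N)})$.

*Inserting $\psi E$ at time $n$* means adding $\psi(f^{-n}x)E$ to $A(x)$. If $\psi$ depends only on coordinates within distance $r$ of $n$, this term has Lipschitz norm at most $CL^r\sup|\psi|$. We make the following insertions.

| Term | Time | Range of $n$ | Bound at regular points | Radius $r$ |
|---|---|---|---|---|
| $\alpha_nE_{32}$ | $-n$ | $500N<n\le M$ | $CL^{2N-1.039n}$ | $n+14N$ |
| $z_nE_{31}$ | $0$ | $N\le n\le1000N$ | $CL^{-n-0.4N}$ | $n$ |
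| $L^{-2N}E_{43}$ | $1$ | | $L^{-2N}$ | $N+1$ |
| $\beta_nE_{24}$ | $n$ | $7N<n\le M/2$ | $CL^{4N-1.8n}$ | $n+N$ |

The bounds on $\alpha_n$ and $\beta_n$ follow from (2), $g_n\ge L^{-bn}$ and $s_n\ge L^{-2N-cn}$. For the second row, (2) gives $|z_N|\le CL^{-(a+b)N}$ and, for $n>N$,
$$|z_n|\le CL^{-bN-a(1-\delta)n}+C\,1_{n\le14N}\,L^{-aN-b(1-\delta)n}.$$

Before inserting a coefficient, replace it by zero wherever $x$ is unmarked or its bound in the table fails. This respects the stated radii and changes nothing at regular points. Call the resulting cocycle $A_N$. Summing over the table gives
$$\|A_N-A\|_{\rm Lip}\le C\big(L^{-3.5N}+NL^{-0.4N}+L^{-N}+L^{-0.6N}\big)\to0 .$$

### Cancellation at good points

Let $x$ be good and $N$ large. Put
$$G_+=A_N^M(fx),\qquad G_-=A_N^{M+1}(f^{-M}x).$$
Only the central marker contributes to these products. Each of $[1,M]$ and $[-M,0]$ contains at most $N+1+\delta M/2$ symbols $1$. Thus $\|G_\pm\|\le L^{2\delta M}$, and any $k$ consecutive symbols in either interval have sum at most $-k+2\delta M$.

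Let $\eta(v)$ be the second coordinate of $G_+v$. Then $\eta(e_1)=0$, $\eta(e_2)=1$, and
$$\eta(e_3)=Q_M+\sum_{7N<n\le M/2}\beta_ns_n=Q.$$

Start a unit vector of $\ker\eta$ at time $1$. Its third and fourth coordinates at time $n$ are $O(L^{2\delta M-cn})$. Its second coordinate vanishes at time $M+1$, so summing backwards gives the same bound for that coordinate. Summing forwards, the first coordinate at time $M+1$ is $O(ML^{(4\delta-c)M})$. Hence
$$\|G_+|_{\ker\eta}\|\le L^{(5\delta-c)M}. \tag{3}$$

Next pull $\eta$ back from time $1$ to time $-n$, where $0\le n\le M$. The resulting covector is
$$\big(-u_{n+1}/U,\ \ h_n,\ \ g_n,\ \ L^{c(x_0+\dots+x_{-n})}\eta(e_4)\big).$$
For $n=0$ this follows from $zQ=-1/U$. The induction step uses the recursion for $g_n$ and the identity
$$h_n=h_{n-1}-u_n/U+1_{n>500N}\,\alpha_ng_{n-1}.$$
By (2), $h_n\le\sum_{i>n}u_i\le L^{\delta M-cn}$ and $g_0\le L^{\delta M}$. The recursion gives $g_M\le CML^{(3\delta-c)M}$. Also $|\eta(e_4)|\le CL^{2\delta M}$. Therefore
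$$\|\eta\circ G_-\|\le L^{(5\delta-c)M}. \tag{4}$$

Split $G_-v$ along $\ker\eta\oplus\mathbb Re_2$. By (3) and (4),
$$\|G_+G_-\|\le CL^{(7\delta-c)M}\le L^{-M/20}. \tag{5}$$

### The exponent drops

Given $\varepsilon>0$, choose $k$ with $k^{-1}\int\log^+\|A^k\|\,d\mu<\varepsilon$. For large $N$, the function $\psi=k^{-1}\log^+\|A_N^k\|$ also has integral less than $\varepsilon$. Averaging over the $k$ ways of cutting a product into blocks of length $k$ gives
$$\log\|A_N^n(y)\|\le\sum_{i<n}\psi(f^iy)+Ck.$$

The windows $[t-M,t+M]$ around good times of an orbit are disjoint. Apply (5) on these windows and the last inequality between them. Birkhoff's theorem gives
$$\lambda_1(A_N,\mu)\le\varepsilon+\mu(\text{good})\big(Ck-\tfrac{M}{20}\log L\big).$$
Since $\varepsilon$ is arbitrary, (1) proves Theorem A. ∎

## 3. Standard planes and the equator

Until the last subsection of §5, the shift is one-sided. Fix $K,D,\kappa\ge1$ with $\kappa\theta<1$. Let $\mathcal C$, with the uniform topology, consist of the cocycles satisfying
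$$\|A^{\pm1}\|\le K,\qquad \operatorname{Lip}(A)\le K,\qquad \|A^n(x)\|\|A^n(x)^{-1}\|\le K\kappa^n .$$
Let $\mathcal M$, with the weak* topology, consist of the invariant probabilities that give mass at least $1/D$ to each admissible word of length two and satisfy
$$D^{-1}\mu(X)\le\mu\big(f^{-t}X\mid[u_0\dots u_t]\big)\le D\mu(X) \tag{6}$$
for all admissible words and all Borel sets $X\subset[u_t]$.

These measures are ergodic. Indeed, by (6) and transitivity, an invariant set of positive measure has density bounded below in all cylinders. By martingale convergence it has full measure.

**Proposition 1.** Let $(A_*,\mu_*)\in\mathcal C\times\mathcal M$ have a gap $\gamma=\lambda_j-\lambda_{j+1}>0$. Then $\lambda_1+\dots+\lambda_j$ is lower semicontinuous at $(A_*,\mu_*)$.

Constants $C,c>0$ now depend only on the data fixed so far. Put $V=\wedge^j\mathbb R^d$, $\hat g=\wedge^jg$, $B=\hat A$ and $B_*=\hat A_*$. Let $\Lambda$ be the top exponent of $(B_*,\mu_*)$. Its second exponent is $\Lambda-\gamma$. For subspaces of $V$, put
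$$\delta(P,P')=\sup\{\operatorname{dist}(v,P'):v\in P,\ |v|\le1\}.$$

### Holonomies

Let $x,y\in[i]$, and let $a=(\dots,a_{-2},a_{-1})$ be a past that can precede $i$. Write $a^nx=a_{-n}\dots a_{-1}x$ and $H_n=A^n(a^ny)A^n(a^nx)^{-1}$.

The matrix $H_n^{-1}H_{n+1}$ is the conjugate by $A^n(a^nx)$ of a matrix $I+O(\theta^nd(x,y))$. It is therefore $I+O((\kappa\theta)^nd(x,y))$, and so is its inverse. Thus $H^a_{x,y}=\lim H_n$ exists, is continuous in $(A,a,x,y)$, and satisfies
$$\|H^a_{x,y}-I\|\le Cd(x,y),\qquad H^a_{y,z}H^a_{x,y}=H^a_{x,z}.$$

A *standard $r$-plane over $i$* is a map $R:[i]\to\mathrm{Gr}_r(V)$ such that $R(y)=\hat H^a_{x,y}R(x)$ for all $x,y\in[i]$, for some past $a$. Every vector of $R(x)$ lies on a standard line contained in $R$. For $x\in[i]$ define
$$R_t(y)=B^t(x_0\dots x_{t-1}y)\,R(x_0\dots x_{t-1}y),\qquad y\in[x_t].$$
This is a standard plane over $x_t$, and it depends only on $x_0,\dots,x_t$. Integrals and events involving $R$ are always restricted to its cylinder $[i]$.

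**Lemma 2.** There is a proper Lipschitz subbundle $E\subset\Sigma\times V$, possibly zero, with these properties.

1. It is invariant under $B_*$ and under the holonomies of $A_*$.
2. The exponents of $B_*|_E$ are at most $\Lambda-\gamma$.
3. Uniformly over standard lines $w$ of $A_*$ not contained in $E$,
$$\frac1n\int\Big(\Lambda n-\log\frac{\operatorname{dist}(B_*^n(x)v,E(f^nx))}{\operatorname{dist}(v,E(x))}\Big)_+d\mu_*(x)\to0,\qquad 0\ne v\in w(x).$$

*Proof.* Let $S(x)$ be the Oseledets hyperplane of vectors with exponent at most $\Lambda-\gamma$. Define
$$E(x)=\{v(x):\ v:\Sigma\to V\text{ is Lipschitz and }v\in S\text{ a.e.}\}.$$
Such sections can be pulled back by $f$ and pushed forward along its branches, since (6) shows that null sets are preserved. Hence $B_*(x)E(x)=E(fx)$.

The set where $\dim E$ is maximal is open, nonempty and forward invariant. Any such subset of a transitive one-sided subshift of finite type is the whole space. So $E$ is a Lipschitz subbundle, contained in $S$ almost everywhere. This proves (2).

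For holonomy invariance we use an orbit argument in the style of Zimmer. Take $x$ with dense forward orbit, and let $O$ be the $\mathrm{GL}_d(\mathbb R)$-orbit of $E(x)$ in the Grassmannian of $V$. It is semialgebraic and homogeneous, hence a locally closed submanifold. The map $E$ takes values in $\overline O$. So $\{y:E(y)\in O\}$ is open, nonempty and forward invariant, and equals $\Sigma$.

The orbit map is a submersion and $E(\Sigma)$ is compact. Thus, for $x,y\in[i]$ and large $n$, we have $E(a^ny)=\hat h_nE(a^nx)$ with $h_n=I+O(\theta^n)$. Bunching gives
$$A_*^n(a^ny)\,h_n\,A_*^n(a^nx)^{-1}\to H^a_{x,y},$$
which proves (1).

Standard lines outside $E$ project to holonomy-invariant line fields in $V/E$. These form a compact family in the uniform topology, parametrized by a past and a line at one point.

Suppose one of them lies in $S/E$ on a set of positive measure. Choose cylinders in which this set has density tending to one, and push forward from them. By (6), a subsequential limit lies in $S/E$ almost everywhere on some $[i]$. It lifts to a Lipschitz section $y\mapsto\hat H^a_{x,y}v$ with $v\notin E(x)$. Extended by zero, this section contradicts the definition of $E$.

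Hence $\operatorname{dist}(v,S(x))/\operatorname{dist}(v,E(x))>0$ almost everywhere, for $0\neq v\in w(x)$. By compactness, the measure of the set where this ratio is less than $s$ tends to zero with $s$, uniformly in $w$. The one-dimensional cocycle on $V/S$ has exponent $\Lambda$, and $E\subset S$. So the integrand in (3), divided by $n$, tends to zero in measure, uniformly in $w$. It is also bounded, which proves (3). ∎

For a standard plane $R$ of any $A\in\mathcal C$, put
$$\Delta(R)=\sup_x\delta(R(x),E(x)).$$
The *expected deficit* of a standard line is
$$\Phi_n(w)=\int\big(\Lambda n+\log\Delta(w)-\log\|B^n(x)|_{w(x)}\|\big)_+\,d\mu(x),$$
where $\log0=-\infty$. We need three perturbation facts. "Neighborhood" always means a neighborhood of $(A_*,\mu_*)$.

**(F1)** There is $\Gamma\ge2$ with the following property. For each $\rho>0$, on some neighborhood, every standard line with $\Delta(w)\ge\rho$ satisfies, for all $x$,
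$$\delta(w(x),E(x))\ge\Delta(w)/\Gamma,\qquad\Delta(w_1)\ge\Delta(w)/\Gamma.$$

For $A_*$ these inequalities hold for all standard lines, by Lemma 2(1). Doubling the constant absorbs the perturbation.

**(F2)** Given $\varepsilon'>0$, there are $\zeta\in(0,1)$, $n_0$ and a neighborhood on which, for all $n\ge n_0$, each of
$$(\log\|B^n\|-\Lambda n)_+,\quad(\log\|\wedge^2B^n\|-(2\Lambda-\gamma)n)_+,\quad(\log Z_n-(\Lambda-\gamma)n)_+$$
has integral at most $\varepsilon'n$. Here $Z_n(x)$ is the supremum of $|B^n(x)v|$ over unit vectors with $\delta(\mathbb RB^t(x)v,E(f^tx))\le\zeta$ for $0\le t\le n$, and is zero if there are none.

The three sequences are subadditive, so it suffices to obtain the bound with $\varepsilon'/2$ at one time. This follows from Kingman's theorem at $(A_*,\mu_*)$ and continuity. For the third sequence, use that $Z_n\le\|B_*^n|_E\|+o(1)$ for fixed $n$, as $\zeta\to0$ and $A\to A_*$.

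**(F3)** After increasing $n_0$, for each fixed $n\ge n_0$ there is a neighborhood on which $\Phi_n(w)\le\varepsilon'n$ for all standard lines.

At $(A_*,\mu_*)$ this holds with $\varepsilon'/2$, by Lemma 2(3) and (F1). For fixed $n$, the deficit is jointly continuous in $A$, $\mu$, the past, and the value of $w$ at one point. The last two parameters range over a compact set.

The task is to obtain a bound like (F3) on a neighborhood independent of $n$.

## 4. Excursions near the equator

The cocycle $B$ need not be fiber-bunched. The next lemma will let us use the bunching of $A$ instead. For $I\subset\mathbb R^a\times\mathbb R^b$, write $I_y=\{z:(y,z)\in I\}$.

**Lemma 3.** Let $I$ be compact and semialgebraic, and let $0<\nu<1$. There is a finite list of pairs $(Y,\omega)$, with $Y$ contained in the projection of $I$ and $0<\omega\le1$, such that the following holds for all small $s>0$. If $\operatorname{dist}((y,z),I)\le s$, then some pair satisfies $\operatorname{dist}(y,Y)\le s^\omega$ and
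$$\operatorname{dist}(z,I_{y'})\le s^{(1-\nu)\omega}\quad\text{for all }y'\in Y\text{ with }|y'-y|\le3s^\omega .$$

*Proof.* Induct on $\dim I$. By $C^1$ cell decomposition [D, Ch. 7], $I$ is a finite union of cells, each projecting by a $C^1$ submersion onto an embedded submanifold. It suffices to treat points within $s$ of one such cell $I^0$, with projection $Y$.

On $I^0$, the semialgebraic function
$$g(y,z)=\sup_{y'\in Y\setminus\{y\}}\frac{\operatorname{dist}(z,I^0_{y'})}{|y-y'|}$$
is finite, because a local $C^1$ section passes through each point. (Put $g=0$ if $Y$ is a point.) There is a compact semialgebraic set $I'\subset\overline{I^0}$ of smaller dimension that contains the frontier of $I^0$ and the discontinuities of $g$.

Łojasiewicz's inequality [BCR, §2.6] gives $g\le C\operatorname{dist}(\cdot,I')^{-q}$ on $\overline{I^0}\setminus I'$, for some $q\ge1$. If $I'$ is empty, $g$ is bounded.

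If $\operatorname{dist}((y,z),I')\le s^{\nu/(2q)}$, apply the induction hypothesis to $I'$ at that scale. Otherwise, a nearest point of $\overline{I^0}$ lies in $I^0$ and has $g\le Cs^{-\nu/2}$. The pair $(Y,1)$ then works for small $s$. ∎

### Standing assumptions for this section

Let $0<\varepsilon'\le\varepsilon$, with $\zeta,n_0$ as in (F2). Let $l\ge n_0$ be an integer and $\rho>0$, with $\Gamma^{-l}\le\zeta$ and $\rho\le\Gamma^{-l-3}$. Assume that $(A,\mu)$ satisfies (F1), (F2), and
$$\Phi_m(w)\le\varepsilon m\quad\text{whenever }n_0\le m\le n\text{ and }\Delta(w)\ge\rho. \tag{H$_n$}$$

A standard line is *$l$-entering* if $\Gamma^{-l-1}<\Delta(w)\le\Gamma^{-l}$. Define stopping times
$$\tau(w)=\min\{t\ge0:\Delta(w_t)>\Gamma^{-l}\},\qquad\tau'(R)=\min\{t\ge0:\Delta(R_t)>\Gamma^{-l-3}\}.$$
Set
$$T_r=\sup\int\min(\tau(w),\tau'(R),n)\,d\mu ,$$
where $w$ is $l$-entering and $R$ is a standard $r$-plane over the same symbol. The pasts of $w$ and $R$ may differ.

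For $r>\dim E$ we have $T_r=0$. The zero plane has $\tau'=\infty$, so $T_0$ bounds the expected truncated length of an excursion. We will show that $T_0\le Cl$.

Fix such a pair $(w,R)$ with $r\le\dim E$. Put $\sigma=\min(\tau(w),\tau'(R))$, extended by zero outside their cylinder. The first step shows that a slowly decaying tail of $\sigma$ produces a long-lived plane of higher dimension.

**Lemma 4.** There are an integer $M\ge2$ and constants $C_1\ge1$ and $c_1,q,\varepsilon_0\in(0,1)$, depending only on the data of Proposition 1, with the following property. Suppose $\varepsilon\le\varepsilon_0$, $m\ge C_1l$, $k=Mm\le n$, and
$$\mu\{\sigma>k\}>\frac1{2M}\mu\{\sigma>m\}.$$
Then some standard $(r+1)$-plane $R'$ satisfies $\mu\{\tau'(R')>c_1k\}\ge q$.

*Proof.* **Step 1: constants.** Choose $\nu\in(0,1)$ and $\gamma_1\in(0,\gamma]$ with
$$\kappa\theta^{(1-\nu)/(1+\nu)}\le e^{-\gamma_1}.$$
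Identify subspaces with their orthogonal projections. Apply Lemma 3 to
$$I=\{(F,\xi):F\in\mathrm{Gr}_{r+1}(V),\ \xi\text{ a unit decomposable }j\text{-vector},\ \xi\perp F\},$$
obtaining a list $\mathcal L$.

Put $s=e^{-\gamma_2k}$, where $\gamma_2=\min(\gamma/2,|\log\theta|/8)$. To each $(Y,\omega)\in\mathcal L$ associate the least integer $t$ with $\theta^t\le s^{(1+\nu)\omega}$. For large $k$, these times satisfy $c_0k\le t\le k/3$, with a constant $c_0\in(0,1)$.

Put $\eta=\gamma_1c_0/16$. Choose $M$ large in terms of $c_0$ and $\eta$, then $C_1$ large, and finally $\varepsilon_0$ small. There are finitely many values of $r$, so the choices can be made independent of $r$.

**Step 2: typical norms.** Some cylinder of length $m+1$ gives $\{\sigma>k\}$ conditional probability at least $1/(2M)$. In that cylinder, outside a set of conditional probability $1/(4M)$, the following inequalities hold for all the times $t$ above:
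$$\begin{gathered}\|B^k(x)\|\ge e^{(\Lambda-\eta)k},\qquad Z_k(x)\le e^{(\Lambda-\gamma+\eta)k},\\ \|B^t(x)\|,\ \|B^t(f^tx)\|\le e^{\Lambda t+\eta k},\qquad\|B^{k-2t}(f^{2t}x)\|\le e^{\Lambda(k-2t)+\eta k},\\ \|\wedge^2B^t(f^tx)\|\le e^{(2\Lambda-\gamma)t+\eta k}.\end{gathered} \tag{7}$$

To see this, delete the first $m$ factors from the products starting at time zero. This costs at most $Cm\le\eta k/2$ in the logarithm, and all remaining lengths lie between $m$ and $n$. Now apply (6) and Markov's inequality. Use (F2) for the upper bounds, and (H$_n$) with a line having $\Delta=1$ for the lower bound. Each inequality fails with conditional probability at most $C\varepsilon/\eta$.

**Step 3: replacing the span by a standard plane.** Since $\sigma$ is not identically zero, $\Delta(R)\le\Gamma^{-l-3}$. By (F1),
$$\delta(w(x),R(x))\ge\Gamma^{-l-2}-\Gamma^{-l-3}\ge\Gamma^{-l-3}.$$
So $F=w\oplus R$ has Lipschitz constant at most $e^{Cl}$. On $\{\sigma>k\}$ we also have $\|B^k|_F\|\le e^{Cl}Z_k$.

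For each pair in $\mathcal L$, the map $F$ varies by at most $e^{Cl}\theta^t\le s^\omega$ on a cylinder $[u]$ of length $t+1$. Fix $x_u\in[u]$. Whenever possible, choose $F_u\in Y$ within $2s^\omega$ of $F(x_u)$, and a standard plane $R^u$ with $R^u(x_u)=F_u$. These choices depend only on the pair and on $u$.

Let $x$ satisfy (7) and $\sigma(x)>k$. Let $\xi$ be a top right singular vector of $B^k(x)$. Since $B=\wedge^jA$, we can choose it decomposable. For unit $v\in F(x)$,
$$|\langle\xi,v\rangle|\le\frac{|B^k(x)v|}{\|B^k(x)\|}\le e^{Cl-(\gamma-2\eta)k}.$$
Projecting $F(x)$ to $\xi^\perp$ shows that $\operatorname{dist}((F(x),\xi),I)\le s$.

Take the pair given by Lemma 3, its time $t$, and $u=x_0\dots x_t$. Then $F_u$ exists and lies within $3s^\omega$ of $F(x)$. So there is a unit decomposable $\xi'\perp F_u$ with $|\xi-\xi'|\le s^{(1-\nu)\omega}$.

The group $\mathrm{SO}(d)$ acts transitively on unit decomposable $j$-vectors. Hence $\xi=\hat h\xi'$ for a rotation $h$ with $\|h-I\|\le C|\xi-\xi'|$. Compose $h$ with the holonomy taking $R^u(x)$ to $F_u$. We obtain $g\in\mathrm{GL}_d(\mathbb R)$ with
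$$\xi\perp\hat gR^u(x),\qquad\|g-I\|\le C\theta^{t(1-\nu)/(1+\nu)}.$$
The bunching of $A$ now gives
$$\|A^t(x)gA^t(x)^{-1}-I\|\le Ce^{-\gamma_1t}.$$
Let $\xi_p$ be the normalization of $(B^p(x)^*)^{-1}\xi$. It follows that
$$|\langle\xi_t,v\rangle|\le Ce^{-\gamma_1t}\quad\text{for unit }v\in R^u_t(f^tx). \tag{8}$$

**Step 4: the new plane grows slowly.** Put $G=B^t(f^tx)$. We have $|B^k(x)^*\xi_k|=\|B^k(x)\|$. Factoring this product at times $t$ and $2t$, (7) gives $|G^*\xi_{2t}|\ge e^{\Lambda t-3\eta k}$.

For a unit vector $v\perp\xi_t$ we have $Gv\perp\xi_{2t}$, and therefore
$$|Gv|\,|G^*\xi_{2t}|\le|Gv\wedge G\xi_t|\le\|\wedge^2G\|.$$
Together with (7) and (8), this yields
$$\|G|_{R^u_t(f^tx)}\|\le Ce^{(\Lambda-\gamma_1)t+4\eta k}\le e^{(\Lambda-\gamma_1/2)t}.$$

This holds, for some pair in $\mathcal L$, with conditional probability at least $1/(4M)$. Apply the pigeonhole principle to the pair and then to $u$, and use (6). We obtain one time $t$ and one standard plane $R'=R^u_t$ with
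$$\mu\big\{y:\|B^t(y)|_{R'(y)}\|\le e^{(\Lambda-\gamma_1/2)t}\big\}\ge\frac1{4MD|\mathcal L|}\ge2q, \tag{9}$$
for a constant $q>0$.

**Step 5: it stays near the equator.** Write $\tau'=\tau'(R')$. When $\tau'$ is finite, choose a standard line $w'\subset R'_{\tau'}$ with $\Delta(w')>\Gamma^{-l-3}$, depending only on $y_0,\dots,y_{\tau'}$. We have
$$\|B^t(f^{\tau'}y)|_{w'}\|\le e^{C\tau'}\|B^t(y)|_{R'}\|.$$

Take $c>0$ small. If $\tau'\le ct$ and the event in (9) occurs, the integrand of $\Phi_t(w')$ at $f^{\tau'}y$ is at least
$$\gamma_1t/2-Cct-(l+3)\log\Gamma\ge\gamma_1t/4.$$
Condition on $y_0,\dots,y_{\tau'}$ and use (6) and (H$_n$). The probability of this situation is at most $4D\varepsilon/\gamma_1\le q$. Thus $\mu\{\tau'>ct\}\ge q$, and we take $c_1=cc_0$. ∎

The second step shows that a long-lived plane must coexist with many new excursions of $w$.

**Lemma 5.** Let $\ell\le n$ be an integer. If a standard $(r+1)$-plane $R'$ satisfies $\mu\{\tau'(R')>\ell\}\ge q$, then
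$$\int\min(\sigma,\ell)\,d\mu\le C(1+T_{r+1}).$$

*Proof.* Let $b$ be the size of the alphabet and $Q$ a large constant, chosen below. Put $h=\lfloor\ell/(3Q)\rfloor$. If $h<b$, then $\ell$ is bounded and we are done. Otherwise put
$$\bar\sigma=\min(\sigma,h),\qquad T=\int\bar\sigma\,d\mu,\qquad W=\sum_{t<h}\bar\sigma\circ f^t .$$
We may assume $T>0$.

The function $\bar\sigma$ is at most $\bar\sigma1_{\sigma\le s}+h1_{\sigma>s}$, which depends only on $x_0,\dots,x_s$. By (6),
$$\int\bar\sigma\cdot(\bar\sigma\circ f^s)\,d\mu\le DT\big(T+h\mu\{\sigma>s\}\big).$$
Summing gives $\int W^2\,d\mu\le4D(hT)^2$. Since $\int W\,d\mu=hT$, the Paley–Zygmund inequality shows that $X=\{W\ge hT/2\}$ has measure at least $1/(16D)$. This event depends only on $x_0,\dots,x_{2h}$.

Some symbol $i$ has $\mu(X\cap[i])\ge1/(16Db)$. From any symbol one can reach $i$ within $b$ steps, and each step has conditional probability at least $D^{-2}$. So, given $x_0,\dots,x_t$, the probability that $f^{t+s}x\in X$ for some $0\le s\le b$ is at least a constant $c>0$.

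Choose $Q$ with $(1-c)^Q\le q/2$, and apply this at the times $t=0,3h,\dots,3h(Q-1)$. With probability at least $1-q/2$,
$$\sum_{t\le\ell-h}\bar\sigma\circ f^t\ge hT/2.$$
Consequently
$$\frac{qhT}4\le\sum_{t\le\ell-h}\int_{\{\tau'(R')>\ell\}}\bar\sigma\circ f^t\,d\mu .$$

On $\{\tau'(R')>\ell\}$, whenever the $t$-th integrand is nonzero, it is at most $\min(\tau(w),\tau'(R'_t),n)$ evaluated at $f^tx$. Conditioning on $x_0,\dots,x_t$ bounds each integral by $DT_{r+1}$. Since $\ell\le Ch$, we get $T\le CT_{r+1}$. Finally, $\min(\sigma,\ell)\le(\ell/h)\bar\sigma$. ∎

**Lemma 6.** If $\varepsilon\le\varepsilon_0$, then $T_0\le Cl$. The constant is independent of $n,l,\rho,\varepsilon,\varepsilon'$ and $(A,\mu)$.

*Proof.* Put $m_p=M^p\lceil C_1l\rceil$. We may assume $m_0\le n$. Let $p$ be the largest positive index with $m_p\le n$ and
$$\mu\{\sigma>m_p\}>\mu\{\sigma>m_{p-1}\}/(2M),$$
or $p=0$ if there is none. Beyond $p$, and up to time $n$, the quantity $m_i\mu\{\sigma>m_i\}$ at least halves at each step. Hence
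$$\int\min(\sigma,n)\,d\mu\le(1+2M)\int\min(\sigma,m_p)\,d\mu .$$

If $p=0$, this is at most $Cl$. Otherwise Lemmas 4 and 5, with $\ell=\lfloor c_1m_p\rfloor$, bound it by $C(1+T_{r+1})$. Thus
$$T_r\le C(l+T_{r+1}).$$
Descend from $T_{\dim E+1}=0$. ∎

## 5. Proof of Theorem B

### Proof of Proposition 1

Fix $0<\varepsilon\le\varepsilon_0$, and make the following choices in order.

1. Put $\varepsilon'=\varepsilon/C_*$, with $C_*$ a large constant. Take $\zeta,n_0$ from (F2) and (F3).
2. Choose $l_0\ge n_0$ with $\Gamma^{-l_0}\le\zeta$, and $J$ with $\sum_{l=l_0}^J1/l\ge1/\varepsilon'$. Put $\rho=\Gamma^{-J-3}$.
3. Choose $N\ge n_0$ with $|\log\rho|\le\varepsilon'N$. Put $n_1=\lceil N/\varepsilon'\rceil$.
4. Choose a neighborhood on which (F1) and (F2) hold, and (F3) holds at all times from $n_0$ to $n_1$.

On this neighborhood (H$_{n_1}$) holds. We show that (H$_n$) implies (H$_{n+1}$) for every $n\ge n_1$. Fix a standard line $w$ with $\Delta(w)\ge\rho$.

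*The initial excursion.* Let $\tau^0$ be the first time with $\Delta(w_t)>\zeta$. On $\{\tau^0>N\}$ we have $\|B^N|_w\|\le Z_N$. There, the integrand of $\Phi_N(w)$ and $(\log Z_N-(\Lambda-\gamma)N)_+$ add up to at least $(\gamma-\varepsilon')N$. By (F2) and (F3), $\mu\{\tau^0>N\}\le C\varepsilon'$. Therefore
$$\int\min(\tau^0,n+1)\,d\mu\le C\varepsilon'n.$$

*Later excursions.* Put $a_l=\sum_{t\le n}\mu\{w_t\text{ is }l\text{-entering}\}$. Since $\sum_la_l\le n+1$, some $l\in[l_0,J]$ satisfies $la_l\le\varepsilon'(n+1)$.

Suppose $\tau^0\le t\le n$ and $\Delta(w_t)<\rho$. Let $s-1$ be the last time before $t$ at which $\Delta>\Gamma^{-l}$. By (F1), $w_s$ is $l$-entering, and $t-s<\min(\tau(w_s),n)$. By (6), the expected number of such times $t$ is at most $Da_lT_0$. Lemma 6 gives
$$\sum_{t\le n}\mu\{\Delta(w_t)<\rho\}\le C\varepsilon'n. \tag{10}$$

*Growth.* Put $\psi_t=(\Lambda N-\log\|B^N(f^tx)|_{w_t}\|)_+$. Always $\psi_t\le CN$. If $\Delta(w_t)\ge\rho$, then (6) and (F3) bound its conditional expectation by $D(\varepsilon'N+|\log\rho|)\le2D\varepsilon'N$.

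Logarithmic growth along a line is additive. Averaging over the $N$ ways of cutting the product into blocks of length $N$, and using (10), we obtain
$$\Phi_{n+1}(w)\le\frac1N\sum_{t\le n}\int\psi_t\,d\mu+CN\le C\varepsilon'n .$$
Here $C$ does not depend on $\varepsilon'$. Taking $C_*\ge C$ completes the induction.

Thus (H$_n$) holds for every $n$ on one fixed neighborhood. Apply it to a line with $\Delta=1$ over each symbol, sum, and let $n\to\infty$. This gives
$$(\lambda_1+\dots+\lambda_j)(A,\mu)\ge\Lambda-C\varepsilon.$$
Since $\varepsilon$ is arbitrary, the proposition follows. ∎

### All exponents, and part (1)

The sums $L_j=\lambda_1+\dots+\lambda_j$ are upper semicontinuous on $\mathcal C\times\mathcal M$, being infima of the continuous functions $n^{-1}\int\log\|\wedge^jA^n\|\,d\mu$. The sums $L_0=0$ and $L_d=\int\log|\det A|\,d\mu$ are continuous. By Proposition 1, $L_j$ is continuous at $(A_*,\mu_*)$ whenever that point has a gap at $j$.

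The sequence $j\mapsto L_j$ is always concave, and at $(A_*,\mu_*)$ it is affine between consecutive indices of the kinds just treated. This gives lower semicontinuity at the remaining indices. Hence **all exponents are continuous on $\mathcal C\times\mathcal M$.**

A fiber-bunched cocycle has a Lipschitz neighborhood contained in some class $\mathcal C$. Equilibrium states of Hölder potentials depend weak*-continuously on the potential and satisfy the Gibbs inequalities with locally uniform constants [Bo]. Those inequalities give (6) for cylinders, hence for Borel sets. So nearby equilibrium states lie in one class $\mathcal M$. This proves part (1).

### Part (2)

Now let $\Sigma$ be two-sided. Near a $3$-bunched cocycle, the bounds defining $\mathcal C$ hold with $\kappa^3\theta<1$.

If $x,x'$ have the same nonnegative coordinates, the telescoping argument of §3 gives the stable holonomy
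$$H^s_{x,x'}=\lim_{m\to\infty}A^m(x')^{-1}A^m(x).$$
The error at step $m$ is $O((\kappa\theta)^m)$. The limit is uniformly bounded and continuous in $A$.

Fix one past for each symbol, and let $\phi(x)$ be $x$ with its past replaced by the one assigned to $x_0$. Set
$$\tilde A(x)=H^s_{fx,\phi(fx)}\,A(x)\,(H^s_{x,\phi(x)})^{-1}=H^s_{f\phi(x),\phi(fx)}\,A(\phi(x)).$$
This cocycle depends only on nonnegative coordinates and has the same exponents as $A$. It depends continuously on $A$ in the uniform topology, and satisfies $\|\tilde A^n\|\|(\tilde A^n)^{-1}\|\le C\kappa^n$.

It remains to estimate its regularity. Suppose $x,y$ agree in all coordinates $\le n$, and put $P_i=A^i(x)^{-1}A^i(y)$. Then $P_{i+1}P_i^{-1}=I+O(\kappa^i\theta^{n-i})$. For $m=\lfloor n/2\rfloor$, this gives
$$P_m=I+O((\kappa\theta)^{n/2}).$$
Suppose also that $x',y'$ agree in all coordinates $\le n$ and have the same nonnegative coordinates as $x,y$, respectively. Applying the estimate to both pairs gives
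$$\|H^s_{x,x'}-H^s_{y,y'}\|\le C(\kappa\theta)^{n/2}.$$

So $\tilde A$ is uniformly Lipschitz for the one-sided metric with parameter $\tilde\theta=(\kappa\theta)^{1/2}$. Since $\kappa\tilde\theta<1$, continuity on $\mathcal C\times\mathcal M$ applies to $\tilde A$ and the one-sided projections of the equilibrium states. This proves part (2). ∎
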